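\documentclass[11pt]{amsart}
\usepackage{amssymb, amsmath, amsthm, url}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rmk}[Thm]{Remark}

\newcommand{\bF}{\overline{\mathbb{F}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\bX}{\overline{X}}
\newcommand{\bH}{\overline{H}}

\begin{document}

\title[Intersection numbers and $F$-zips]
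{Intersection numbers over finite fields and the existence of $F$-zips of arbitrary weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we will study which invariants of de Rham cohomology in characteristic $p$ are attained in a smooth projective family defined over a number field. Assume that the monodromy is dense in the symplectic or orthogonal group. We will prove that, for every large $p$, each $F$-zip whose codimension is less than the number of moduli occurs in the family, and does so in the expected dimension. The weight is arbitrary, so the family need not map to a Shimura variety.

As an application, we will prove that in every large characteristic, smooth hypersurfaces of given degree and dimension attain every $p$-rank. We will also prove that Calabi--Yau hypersurfaces of dimension at least $3$ attain every finite height allowed by the bound of van der Geer and Katsurada. For quintic threefolds, these are the heights $1,2,\ldots,102$.
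\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{On intersection numbers over finite fields}
Building on Gross and Keating \cite{GK}, Cho and Yamauchi proved in \cite{CY} that two modular correspondences which meet properly have the same intersection number in every odd characteristic as over $\C$. Their proof treats the ordinary and the supersingular locus separately, the latter by means of the Siegel series. They also proposed that intersection numbers on the special fibers of $\mathrm{GSpin}(n,2)$ Shimura varieties should be controlled by characteristic $0$. The local identity of Kudla which motivated their work has since been proved by Li and Zhang \cite{LZ}.

Behind their proposal lies a question which makes sense for any smooth projective family. The special fiber of the base is stratified by invariants of Frobenius, which have no counterpart in characteristic $0$. Does the Hodge theory of the generic fiber decide which strata are nonempty, and what their dimensions are? On a Shimura variety, one can use special points, Hecke correspondences and $p$-adic uniformization. For a general family none of these is available, and there is no Siegel series with which to count points. We will answer the question, for large $p$, for the strata defined by de Rham cohomology.

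\subsection{On the $F$-zip stratification}
Moonen and Wedhorn \cite{MW} observed that the Hodge filtration, the conjugate filtration and the Cartier isomorphism form a discrete invariant of de Rham cohomology, which they called an $F$-zip. For given Hodge numbers there are finitely many $F$-zips, and their classification and closure relations are known by \cite{MW} and \cite{PWZ}. The dimension of the automorphism group of an $F$-zip is its expected codimension in a family. We simply call it the \textit{codimension}. In weight $1$, the resulting strata are the Ekedahl--Oort strata.

Much less is known about which $F$-zips come from varieties when the period domain is not Hermitian. Koblitz \cite{Kob} studied the stratification of the space of hypersurfaces by the Hasse--Witt matrix, and Illusie \cite{Ill1} proved that a general complete intersection is ordinary. Ogus \cite{Og} studied the Hasse locus of a Calabi--Yau family. Van der Geer and Katsurada \cite{vdGK} proved that the Artin--Mazur height of a Calabi--Yau $n$-fold is infinite or at most $h^{1,n-1}+1$. Kawakami, Takamatsu and Yoshikawa \cite{KTY} found examples of large height in characteristic $2$, including a quintic threefold of height $60$.

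The class of a stratum can be computed on a compactification of the base. The difficulty is that the whole intersection could lie on the boundary.

\subsection{Existence of $F$-zips}
Let $\cY\to X$ be a smooth projective family of relative dimension $n$ over a number field. Let $H$ be its middle de Rham cohomology, or the orthogonal complement in it of some products of divisor classes. Let $d$ be the dimension of the image of the period map of $H$. Put $k=\bF_p$. The terms `big monodromy' and `admissible' are defined in Section \ref{secnot}. The second only asks that the Hodge numbers, and a sign when $n$ is even, agree with those of $H$.

\begin{Thm}\label{main}(Section \ref{secproof})
Assume that $H$ has big monodromy. Let $U$ be a dense open subset of $X$. Then the following hold for all large $p$.
\begin{enumerate}
\item Every admissible $F$-zip of codimension $c<d$ is isomorphic to $H_x$ for some $x\in U(k)$. Every admissible $F$-zip of codimension $d$ has a specialization of this form.
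\item Assume that $\dim X=d$ and that $U$ is small enough. Then the locus in $U_k$ of an admissible $F$-zip of codimension $c$ has pure dimension $d-c$ if $c<d$, and is finite if $c\geq d$.
\end{enumerate}
\end{Thm}

Since $U$ is arbitrary, the strata in (1) become Zariski dense in $X$ as $p$ grows. The statement includes weight $1$ and the K3 type, where the strata come from a Shimura variety. Our concern is with all the other cases.

\subsection{Applications to hypersurfaces}

\subsubsection{The Hasse--Witt matrix}
A Frobenius module is a finite dimensional $k$-vector space with a Frobenius-linear endomorphism. It is determined by its dimension and by the sizes $\lambda_1,\lambda_2,\ldots$ of the Jordan blocks of its nilpotent part. The \textit{$p$-rank} of a smooth hypersurface $Y$ of dimension $n$ is the dimension of the part of $H^n(Y,\cO_Y)$ on which Frobenius is bijective.

\begin{Thm}\label{thmhw}(Section \ref{secapp1})
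Let $n\geq 2$ and $D\geq n+2$. Put
\[
h=\binom{D-1}{n+1},\qquad d=\binom{D+n+1}{n+1}-(n+2)^2 .
\]
For all large $p$, every Frobenius module of dimension $h$ with $\sum_{i,j}\min(\lambda_i,\lambda_j)<d$ is isomorphic to $H^n(Y,\cO_Y)$ for some smooth hypersurface $Y\subset\PP^{n+1}_k$ of degree $D$. In particular, each of $0,1,\ldots,h$ is the $p$-rank of such a hypersurface.
\end{Thm}

\subsubsection{The height of Calabi--Yau hypersurfaces}

\begin{Thm}\label{thmht}(Section \ref{secapp2})
Let $n\geq 3$. For all large $p$, the finite Artin--Mazur heights of smooth hypersurfaces of degree $n+2$ in $\PP^{n+1}_k$ are exactly
\[
1,\ 2,\ \ldots,\ h^{1,n-1}+1,\qquad\text{where } h^{1,n-1}=\binom{2n+3}{n+1}-(n+2)^2 .
\]
\end{Thm}

Thus the bound of \cite{vdGK} is attained in every dimension $n\geq 3$.

\subsection{The method}
We cut out a stratum in several steps, using the inductive structure of zip data from \cite{PWZ}. At step $j$, the new condition says that a flag, which is horizontal for the Gauss--Manin connection, lies in a Schubert variety. This flag has degree $O(p^{j+1})$, whereas the boundary that we must avoid has degree $O(p^j)$. The gap of one power of $p$ will make the boundary contribution negligible. This is the principle behind Hrushovski's twisted Lang--Weil estimate \cite{Hr}. Here the flag solves a differential equation, so that estimate does not apply.

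The principle needs bounds for local intersection multiplicities which are uniform in $p$. We obtain them from the Ax--Schanuel theorem of \cite{BCFN} and \cite{BT}. The idea of carrying this theorem to large characteristic through jets appears in work of Urbanik \cite{Ur} and of Urbanik and Yang \cite{UY}, who use it to constrain unlikely intersections. Our upper bound for the dimension (Proposition \ref{propdim}) is of the same kind. To produce points, we combine the theorem with a non-archimedean implicit function argument (Lemma \ref{lemloj}).

The main term is a Chern number of Hodge bundles. We prove that it is positive by using Kostant's theorem \cite{Kos} in the way found by Robles \cite{Rob}, together with the Ax--Schanuel theorem. Finally, we discard degenerate solutions by an auxiliary function, following Stepanov \cite{St} and St\"ohr--Voloch \cite{SV}.

\subsection{Speculation}
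We state what is not proved here. We give no explicit lower bound for $p$. In the extreme case $c=d$, we control the $F$-zip only up to the specializations described in Theorem \ref{thmcount}; this is enough for Theorem \ref{thmht}. We obtain lower bounds for intersection numbers, and no exact formula of the kind proved in \cite{CY}. We expect that for $c=d$ almost all intersection points are transversal and have the generic type. We also expect an analogue of Theorem \ref{main} for Newton polygons in arbitrary weight.

\subsection{Organizations}
Section \ref{secnot} fixes notations. Section \ref{seczip} describes a stratum by a sequence of Schubert conditions, and Section \ref{sechor} bounds dimensions and local multiplicities. We compute the main term in Section \ref{secdeg}. Section \ref{seccount} contains the inductive estimate and the proof of Theorem \ref{main}. The two applications are in Sections \ref{secapp1} and \ref{secapp2}.

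\section{Notations}\label{secnot}

\begin{itemize}
\item Let $R$ be a ring of $S$-integers in a number field, embedded in $\C$. We allow ourselves to enlarge $R$ finitely many times. An object defined over $R$ is called \textit{fixed}. `For large $p$' means for every homomorphism $R\to k=\bF_p$ with $p$ large enough. Constants in $O(\cdot)$ depend only on fixed objects. The Frobenius is denoted by $\sigma$.

\item Let $X$ be smooth and geometrically connected. Let $\cY\to X$ be smooth and projective, with geometrically connected fibers of dimension $n$. Let $H$ be the orthogonal complement in $H^n_{\mathrm{dR}}(\cY/X)$ of a nondegenerate subspace, possibly zero, spanned by products of Chern classes of line bundles on $\cY$. Let $r$ be its rank and $h^i$ the rank of $\Gr^i_{\Fil}H$.

\item Let $V=\bigoplus_{i=0}^nV^i$ be a free $\Z[1/2]$-module with $\mathrm{rank}\,V^i=h^i$. We give it a split $(-1)^n$-symmetric perfect pairing under which $V^i$ is dual to $V^{n-i}$. Let $\widehat G$ be its isometry group and $G$ the identity component.

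\item We say that $H$ has \textit{big monodromy} if the identity component of the Zariski closure of its monodromy group is $G_\C$, and $G_\C$ is almost simple. For even $n$, the last condition means $r\geq 3$ and $r\neq 4$.

\item Let $\mu$ be a cocharacter of the similitude group acting on $V^i$ with weight $i$. It defines opposite parabolic subgroups $P,P^-$ of $G$, where $P$ stabilizes each $\bigoplus_{l\geq i}V^l$. Let $L=P\cap P^-$ and let $T\subset L$ be a split maximal torus. A bar denotes the projection from a parabolic subgroup containing $T$ to its Levi subgroup containing $T$.

\item An \textit{$F$-zip} is a space with a $(-1)^n$-symmetric perfect pairing, a descending filtration $\Fil^\bullet$, an ascending filtration $C_\bullet$, and isomorphisms
\[
\varphi_i:\sigma^*\Gr^i_{\Fil}\longrightarrow C_i/C_{i-1},
\]
all compatible with the pairing. For large $p$, the bundle $H$ on $X_k$ is a family of $F$-zips, with $C_\bullet$ the conjugate filtration (cf.\ \cite{MW}).

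\item A \textit{frame} is an isometry with $V$ which carries $\Fil^i$ to $\bigoplus_{l\geq i}V^l$. In a frame, an $F$-zip is given by an element $g\in\widehat G(k)$ which maps $V^i$ into $C_i$ and induces $\varphi_i$. It is unique modulo the unipotent radical $R_uP^-$ on the right. Changing the frame by $\pi\in P(k)$ replaces $g$ by $\pi g\,\sigma(\bar\pi)^{-1}$. These two operations define the \textit{orbit} of $g$. The $F$-zips given by points in the closure of this orbit are the \textit{specializations}.

\item The sign $\det g=\pm1$ is an invariant of the $F$-zip. For $H$, it is constant on $X_k$. An $F$-zip is \textit{admissible} if it has the same Hodge numbers and sign as $H$.

\item Fix a finite subset $\mathcal W$ of $N_{\widehat G}(T)(\Z[1/2])$ meeting every coset of $T$. Every orbit contains an element of $\mathcal W$ by Theorem 1.5 of \cite{PWZ}. An isomorphism class is a finite union of orbits of the same dimension. The codimension of an $F$-zip is the codimension of its orbit in $\widehat G$.
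\end{itemize}

\begin{Def}\label{defprep}
We say that $(X,H)$ is \textit{prepared} if the following hold.
\begin{enumerate}
\item $X=\{\ell\neq0\}$, where $\ell$ is a section of a very ample line bundle $\cO(1)$ on a smooth projective variety $\bX$. There is an \'etale map $X\to\A^d$, and the period map is an immersion.
\item $H$ has a frame over $X$.
\item The variation of Hodge structure extends to the complement of a normal crossings divisor in $\bX$, with unipotent local monodromy. For large $p$, the $F$-zip structure extends to the canonical extension $\bH$ on $\bX_k$.
\end{enumerate}
\end{Def}

\begin{Lem}\label{lemprep}
If $\dim X=d$, then $(X,H)$ becomes prepared after replacing $X$ by a variety \'etale over it.
\end{Lem}

\begin{proof}
A frame exists over a finite extension of the function field. By \cite{ALT}, after an alteration of the base and a modification of the total space, the family extends to a semistable family over a smooth projective base $\bX$. Over a dense open subset, $H$ is an orthogonal direct summand of the cohomology of the new family, compatibly with all structures.

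The logarithmic de Rham and Hodge cohomology sheaves of a semistable family are locally free and give the canonical extension. For large $p$, the conjugate spectral sequence degenerates, and the logarithmic Cartier isomorphism gives an $F$-zip on $\bX_k$ (see \cite{Ill2} and \cite{IKN}). The projector onto $H$ extends to the canonical extension. It respects the $F$-zip structure because it does so generically. We now shrink $X$ to obtain (1).
\end{proof}

A prepared pair remains prepared when we remove a hypersurface section and replace $\cO(1)$ by a power. A \textit{form of degree $D$} is a section of $\cO(D)$ on $\bX_k$. A function on $X_k$ \textit{has degree at most $D$} if it is such a form divided by $\ell^D$.

The map $X\to\A^d$ gives a meaning to $x+t$ for $x\in X$ and formal variables $t=(t_1,\ldots,t_d)$. Let $\fm=(t_1,\ldots,t_d)$. Let
\[
\tau(x;t)\in G(\cO(X_\Q)[[t]])
\]
be the parallel transport from $x$ to $x+t$, written in the frame. Its denominators are factorials, so it can be reduced to characteristic $p$ modulo $\fm^p$. A map $f$ from an open subset of $X_k$ to a $G$-variety is called \textit{horizontal} if
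\[
f(x+t)\equiv\tau(x;t)f(x)\pmod{\fm^p}.
\]

\begin{Lem}\label{lemg}
Let $(X,H)$ be prepared. The map $g:X_k\to\widehat G/R_uP^-$ is horizontal. For each $i$ and each basis vector $v$ of $V^i$, the coordinates of the vectors
\[
g(\det V^{<i}),\qquad g(\det V^{<i}\wedge v)
\]
have degree $O(p)$.
\end{Lem}

\begin{proof}
The conjugate filtration is horizontal. The maps $\varphi_i$ are horizontal for the canonical connection on a Frobenius pull-back (Section 7 of \cite{Katz}). Hence the displayed vectors are horizontal. They define an immersion of $\widehat G/R_uP^-$ into an affine space, so Taylor's formula gives the first claim.

Each of these vectors is obtained from the Frobenius pull-back of a fixed rational section by applying a map of vector bundles on $\bX_k$. Thus it has a pole of order $O(p)$ along $\ell=0$.
\end{proof}

\section{An inductive description of the strata}\label{seczip}

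This section is a version, in root coordinates, of the induction in Section 4 of \cite{PWZ}. We give the proofs in the form that we need.

Fix $\omega\in\mathcal W$. Let $\iota$ be conjugation by $\omega$ and put $\phi=\iota\sigma=\sigma\iota$. We replace the element $g$ attached to an $F$-zip of sign $\det\omega$ by $g\omega^{-1}\in G$. The orbit of $\omega$ then becomes an orbit through $1$.

For a root $\alpha$ of $G$ and $i\in\Z$, put $\mu_i(\alpha)=\langle\omega^{-i}\alpha,\mu\rangle$. This sequence is periodic in $i$. For $j\geq0$, we define the following subgroups by conditions on their roots:
\[
\left\{
\begin{array}{ll}
G_j: \mu_1=\cdots=\mu_j=0 & \text{(a Levi subgroup of $G$)};\\
P_j\subset G_j: \mu_0\geq0,\qquad Q_j\subset G_j:\mu_{j+1}\leq0 & \text{(parabolic subgroups)};\\
U_j\subset G_j:\mu_{j+1}>0,\qquad N_j\subset U_j:\mu_0<0 & \text{(unipotent subgroups)}.
\end{array}\right.
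\]
Thus $G_0=G$, $P_0=P$ and $Q_0=\iota(P^-)$. The Levi subgroups of $P_j$ and $Q_j$ are $G_j\cap L$ and $G_{j+1}$, and $\iota$ maps the first onto the second. The group
\[
E_j=\{(\pi,q)\in P_j\times Q_j\mid \bar q=\phi(\bar\pi)\}
\]
has dimension $\dim G_j$ and acts on $G_j$ by $g\mapsto\pi gq^{-1}$. The $E_0$-orbits correspond to the orbits of Section \ref{secnot}. For large $j$, we have $P_j=Q_j=G_j$. Then $E_j$ acts transitively with finite stabilizers, by Lang's theorem. Put
\[
m_j=\dim N_j,\qquad d_j=\sum_{i\geq j}m_i .
\]

Each element of the open set $G_j^\circ=U_jQ_j$ is written uniquely as
\begin{equation}\label{eqdec}
g=b\nu q,\qquad b\in U_j\cap P,\quad\nu\in N_j,\quad q\in Q_j .
\end{equation}
We define its \textit{successor} to be
\[
g'=\bar q\,\phi(\bar b)\in G_{j+1}.
\]

Choose a Borel subgroup $B\supset T$ of $G$ containing every root for which the first nonzero term of $\mu_0,\mu_{-1},\mu_{-2},\ldots$ is positive. Then $R_uP\subset B\subset P$. Put
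\[
\cF_j=G_j/Q_j,\qquad\Omega_j^\circ=(U_j\cap B)Q_j/Q_j .
\]
The latter is an orbit of $B\cap G_j$, so its closure $\Omega_j$ is a Schubert variety.

\begin{Lem}\label{lemzip}
\begin{enumerate}
\item If $g\in G_j^\circ$ has $\nu=1$, then $g$ and $g'$ are $E_j$-equivalent.
\item Two $E_{j+1}$-equivalent elements of $G_{j+1}$ are $E_j$-equivalent.
\item The orbit $E_j\cdot1$ has codimension $d_j$ in $G_j$.
\item We have $gQ_j\in\Omega^\circ_j$ if and only if $g\in G_j^\circ$, $\nu=1$ and $\iota(\bar b)Q_{j+1}\in\Omega^\circ_{j+1}$. The codimension of $\Omega_j$ in $\cF_j$ is $d_j$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) The pair $(b^{-1},\phi(\bar b)^{-1})$ carries $bq$ to $q\phi(\bar b)$. This equals $g'$ modulo $R_uQ_j$.

(2) For $e\in P_j\cap Q_j$, let $e_P$ and $e_Q$ be its projections to the Levi subgroups of $P_j$ and $Q_j$. The homomorphism $e\mapsto(e_Q,\phi(e_P))$ maps $P_j\cap Q_j$ onto $E_{j+1}$, as one sees on the torus and the root groups. Its kernel on points is $R_uP_j\cap R_uQ_j$, which has dimension $m_j$. The pair $(e,\phi(e_P))\in E_j$ carries $y\in G_{j+1}$ to $e_Qy\phi(e_P)^{-1}$ modulo $R_uQ_j$. This proves (2).

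(3) The stabilizer of $1$ in $E_j$ is the inverse image, under this homomorphism, of the stabilizer of $1$ in $E_{j+1}$. By descending induction it has dimension $d_j$.

(4) An element $b\nu$ of $U_j$ lies in $B$ if and only if $\nu=1$ and $\bar b\in B$. Since $\mu_i(\omega\alpha)=\mu_{i-1}(\alpha)$, the map $\iota$ carries $U_j\cap L$ onto $U_{j+1}$, and $U_j\cap L\cap B$ onto $U_{j+1}\cap B$. Both claims follow.
\end{proof}

Starting from $g_0\in G$, we put $g_{j+1}=g_j'$ as long as $g_j\in G_j^\circ$. We write
\[
g_j=b_j\nu_jq_j,\qquad u_j=b_j\nu_j,\qquad a_j=\phi(\bar b_j).
\]
The elements $u_j$, $\bar q_j$, $a_j$ and $g_{j+1}$ depend only on $g_0$ modulo $R_uQ_0$. The key point is that the coordinates of $a_j$ are $p$-th powers.

\begin{Cor}\label{corlocal}
In a neighborhood of $1$, the orbit $E_0\cdot 1$ is the set where $\nu_j=1$ for all $j$.
\end{Cor}

\begin{proof}
Each map $g\mapsto(\nu,\bar q)$ is smooth, and each $a_j$ has zero differential. Thus the equations $\nu_j=1$ define a smooth subvariety of codimension $d_0$ through $1$. It is contained in the orbit by Lemma \ref{lemzip}.(1)--(2), and it has the same dimension by Lemma \ref{lemzip}.(3).
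\end{proof}

\section{Horizontal maps and local intersection multiplicities}\label{sechor}

Until the end of Section \ref{subsecind}, we assume that $(X,H)$ is prepared and has big monodromy.

\subsection{A uniform bound}
We use the following form of the Ax--Schanuel theorem.

\begin{Thm}[Theorem A of \cite{BCFN}; see also \cite{BT}]\label{thmas}
Give $X_\C\times G_\C$ the flat connection defined by $H$. Let $W$ be an irreducible algebraic subvariety, and let $W'$ be an irreducible component of the intersection of $W$ with a leaf. If $\dim W-\dim W'<\dim G$, then the monodromy of $H$ on the Zariski closure of the projection of $W'$ is not dense in $G_\C$.
\end{Thm}

Let $Q$ be a fixed parabolic subgroup of $G$. Let $(W_a)_{a\in A}$ be a fixed algebraic family of locally closed subschemes of $X\times G/Q$, of codimension at least $e$. For a point $(x,f)$ of $W_a$, consider the formal scheme
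\begin{equation}\label{eqgerm}
\{t\mid(x+t,\tau(x;t)f)\in W_a\}.
\end{equation}

\begin{Prop}\label{propas}
Put $\rho=\max(0,d-e)$. There are a fixed hypersurface $Z\subset X$ and an integer $N$ with the following properties.
\begin{enumerate}
\item In characteristic $0$, the formal scheme (\ref{eqgerm}) has dimension at most $\rho$ if $x\notin Z$. If $\rho=0$, its length is less than $N$.
\item Let $p$ be large, $a\in A(k)$, and $f$ a horizontal map from an open subset of $(X\setminus Z)_k$ to $G/Q$. Then the scheme $\{x\mid(x,f(x))\in W_a\}$ has dimension at most $\rho$. If $\rho=0$, its local rings have length less than $N$.
\end{enumerate}
\end{Prop}

\begin{proof}
A Noetherian local ring $\cO$ has dimension greater than $\rho$ if and only if
\begin{equation}\label{eqhs}
\mathrm{length}(\cO/\fm^{i+1})\geq\binom{i+\rho+1}{\rho+1}\quad\text{for all $i$}.
\end{equation}
For the ring of (\ref{eqgerm}), each of these inequalities is a closed condition on $(a,x,f)$. Hence, in characteristic $0$, the triples satisfying all of them form a closed set $W^{\mathrm{bad}}$. It is already defined by the inequalities with $i<N$, for some $N$.

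Let $(a,x,f)$ be a complex point of $W^{\mathrm{bad}}$. We apply Theorem \ref{thmas} to the inverse image of $W_a$ in $X\times G$. It shows that $x$ lies on a subvariety $X'$ of positive dimension whose monodromy is not dense. Suppose that $x$ is Hodge generic. Then the connected monodromy group of $X'$ is normal in $G$, by Theorem 1 of \cite{An}. It is nontrivial, because the period map is not constant on $X'$. This is impossible, since $G$ is almost simple.

Thus the image of $W^{\mathrm{bad}}$ in $X$ is a constructible set with no Hodge generic point. It is therefore contained in a hypersurface $Z$. Outside $Z$, one of the inequalities (\ref{eqhs}) with $i<N$ fails at each point. This is the emptiness of a fixed scheme, so it remains true for large $p$.

The scheme in (2) agrees with (\ref{eqgerm}) modulo $\fm^p$, so the bound on dimension follows in both cases. If $\rho=0$, the failure of the $i$-th inequality gives $\fm^i\cO=0$ by Nakayama's lemma, and the length is at most $i$.
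\end{proof}

\subsection{The refined conjugate filtration}\label{subsecref}
Fix $\omega\in\mathcal W$, and consider only those $R\to k$ for which $H$ has sign $\det\omega$. We apply Section \ref{seczip} to $g_0(x)=g(x)\omega^{-1}$. Let $X_j\subset X_k$ be the open set where $g_i\in G_i^\circ$ for all $i<j$. On $X_j$, we have the maps
\[
z_j=(x,u_0,\ldots,u_{j-1})\in\Theta_j:=X\times U_0\times\cdots\times U_{j-1},\qquad f_j=g_jQ_j\in\cF_j .
\]

Let $Q^{(j)}$ be the parabolic subgroup $Q_j\cdot R_uQ_{j-1}\cdots R_uQ_0$ of $G$. Multiplication identifies $U_0\times\cdots\times U_{j-1}\times\cF_j$ with an open subset of $G/Q^{(j)}$. In these coordinates, parallel transport has the form
\begin{equation}\label{eqflow}
(z,f)\longmapsto\bigl(z(t),\ \tau_j(z;t)f\bigr),\qquad\tau_j\in G_j(\cO(\Theta_{j,\Q})[[t]]).
\end{equation}

\begin{Lem}\label{lemhor}
The map $u_0\cdots u_{j-1}f_j:X_j\to G/Q^{(j)}$ is horizontal.
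\end{Lem}

\begin{proof}
We have $g_ia_i\in u_ig_{i+1}R_uQ_i$. By induction, the map equals $g_0a_0\cdots a_{j-1}Q^{(j)}$. Now $g_0$ is horizontal by Lemma \ref{lemg}, and each $a_i$ is constant modulo $\fm^p$.
\end{proof}

\begin{Prop}\label{propdim}
There is a fixed dense open subset of $X$ on which, for large $p$, the locus of any $F$-zip of codimension $c$ has dimension at most $\max(0,d-c)$.
\end{Prop}

\begin{proof}
It suffices to treat the orbit of one $\omega\in\mathcal W$, so that $c=d_0$. Take $j$ so large that $U_j$ is trivial. Let $W\subset G/Q^{(j)}$ be the subvariety of codimension $c$ on which all the $\nu_i$ equal $1$.

Let $x$ be a point of the locus. After changing the frame by a constant $\pi\in P(k)$, we have $g_0(x)=1$. The map of Lemma \ref{lemhor}, formed in the new frame, is $\pi$ times a horizontal map. By Corollary \ref{corlocal}, the locus near $x$ is the set where this horizontal map lies in $\pi^{-1}W$. We conclude by applying Proposition \ref{propas} to the family $(X\times\pi^{-1}W)_{\pi\in P}$.
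\end{proof}

\section{The degree of the conjugate filtration}\label{secdeg}

Let $f$ be a morphism from a reduced scheme $S$ of pure dimension $m$ to a flag variety. Let $\Omega$ be a Schubert variety of codimension $m$. We put
\[
\deg_\Omega(f)=f_*[S]\cdot[\Omega],
\]
where $f_*[S]$ is defined using any compactification of $S$ to which $f$ extends. We will use two standard facts, valid in any characteristic.
\begin{itemize}
\item For general $\gamma$ in the group, $\deg_\Omega(f)$ is the number of points of $f^{-1}(\gamma^{-1}\Omega)$, counted with intersection multiplicities. These points lie in any given dense open subset of $S$ (cf.\ \cite{Kl}).
\item The sum of the multiplicities of the isolated points of $f^{-1}(\Omega)$ is at most $\deg_\Omega(f)$ (Section 12.2 of \cite{Ful}).
\end{itemize}

The goal of this section is the following result on the conjugate filtration $f_0:X_k\to\cF_0$.

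\begin{Prop}\label{propdeg}
Let $\Omega\subset\cF_0$ be a Schubert variety of codimension $d$. There is $\kappa>0$, independent of $p$, such that
\[
\deg_\Omega(f_0)=\kappa p^d+O(p^{d-1}).
\]
\end{Prop}

The class $[\Omega]$ is a rational characteristic class $\chi$ of the tautological $G_1$-torsor on $\cF_0$. Let $\cL$ be the $L$-torsor on $\bX$ given by $\Gr_{\Fil}\bH$. We define
\[
\kappa=\int_{\bX}\chi(\iota_*\cL).
\]
The proposition follows from the next two lemmas.

\begin{Lem}
We have $\deg_\Omega(f_0)=\kappa p^d+O(p^{d-1})$.
\end{Lem}

\begin{proof}
Let $\mathcal T\to\bX$ be the flag bundle of $\bH$ with fiber $\cF_0$. The conjugate filtration is a section of $\mathcal T_k$. The isomorphisms $\varphi_i$ identify the pull-back of the tautological torsor with $\sigma^*\iota_*\cL$. Hence $\chi$ has degree exactly $\kappa p^d$ on this section.

The frame gives a map $\mathcal T|_X\to\cF_0$. We resolve it by a fixed projective birational morphism $\mathcal T'\to\mathcal T$ which is an isomorphism over $X$. We may assume that $\mathcal T'$ is smooth, and that the divisor $\ell=0$ has smooth components $D_a$. The pull-backs of $[\Omega]$ and $\chi$ to $\mathcal T'$ agree over $X$. So their difference is a sum of push-forwards of fixed classes $\alpha_a\in\mathrm{CH}^{d-1}(D_a)_\Q$. Let $X'$ be the strict transform of the section. We have to show that
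\[
\alpha_a\cdot(D_a\cdot X')=O(p^{d-1}).
\]

Choose an ample class on $\mathcal T'$ of the form $\mathcal A=\mathcal A_0-\mathcal E$, where $\mathcal A_0$ is ample on $\mathcal T$ and $\mathcal E$ is effective and exceptional. The class $\alpha_a$ is a fixed linear combination of monomials in Chern classes of globally generated bundles. Hence its degree on an effective cycle is bounded, in absolute value, by a fixed multiple of the $\mathcal A$-degree. Finally,
\[
\mathcal A^{d-1}\cdot D_a\cdot X'\leq\mathcal A^{d-1}\cdot\cO(1)\cdot X'\leq\mathcal A_0^{d-1}\cdot\cO(1)\cdot X'=O(p^{d-1}),
\]
because $\mathcal A_0$ restricts to the section as a fixed class plus $p$ times a fixed class.
\end{proof}

\begin{Lem}\label{lempos}
We have $\kappa>0$.
\end{Lem}

\begin{proof}
We work over $\C$. Let $\fg=\bigoplus\fg^i$ be the grading given by $\mu$. The tangent space of the compact dual $G/P$ at its base point is $\mathfrak u=\bigoplus_{i<0}\fg^i$. By Griffiths transversality and integrability, the tangent space of $X$ at each point maps isomorphically onto an abelian subspace $\mathfrak a$ of $\fg^{-1}$.

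\textit{Step 1: $\kappa$ as an integral.}
The map $\iota$ identifies $G/P^-$ with $\cF_0$. The Chevalley involution identifies $G/P^-$ with $G/P$, and acts by $(-1)^d$ on characteristic classes of degree $d$. Both preserve Schubert classes. Thus $\kappa=(-1)^d\int_{\bX}\chi'(\cL)$, where $\chi'$ gives the class of the closure of a Schubert cell $\mathcal C$ of codimension $d$ in $G/P$.

Consider the Chern--Weil form of $\chi'$ on $G/P$ which is invariant under a compact form of $G$. It restricts to a hermitian form $\xi$ on $\bigwedge^d\fg^{-1}$, invariant under a compact form of $L$. On vectors in $\fg^{-1}$, the curvature of the Hodge metric is the negative of the curvature on the compact dual (cf.\ \cite{GS}). Moreover, Chern forms of Hodge metrics compute Chern numbers of canonical extensions (Section 5 of \cite{CKS} and Theorem 5.20 of \cite{Kol}). This also covers the Euler class of the middle piece when $n$ and $r$ are even. Indeed, that class is a polynomial in the Chern classes of the Hodge bundles of $H$ and of the two summands of $\bigwedge^{r/2}H$. Therefore $\kappa$ is the integral over $X(\C)$ of the density $\xi|_{\bigwedge^d\mathfrak a}$.

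\textit{Step 2: the density is nonnegative} (cf.\ \cite{Rob}).
Since $\mathfrak a$ is abelian, $\bigwedge^d\mathfrak a$ lies in the kernel $\mathcal K$ of the boundary map
\[
\textstyle\bigwedge^d\fg^{-1}\longrightarrow\bigwedge^{d-2}\fg^{-1}\otimes\fg^{-2}.
\]
This kernel is the part of weight $-d$ of the Lie algebra homology $H_d(\mathfrak u)$. By Kostant's theorem \cite{Kos}, $H_d(\mathfrak u)$ is a multiplicity free $L$-module with one summand $\mathcal K_{\mathcal D}$ for each Schubert cell $\mathcal D$ of dimension $d$. That summand is generated by the top exterior power of the tangent space of $\mathcal D$, moved to the base point. It occurs in $\mathcal K$ exactly when this tangent space lies in $\fg^{-1}$.

Fix an invariant hermitian metric. By Schur's lemma, we have on $\mathcal K$
\[
\xi=\sum_{\mathcal D}c_{\mathcal D}\|\mathrm{pr}_{\mathcal D}\|^2 ,
\]
where $\mathrm{pr}_{\mathcal D}$ is the projection to $\mathcal K_{\mathcal D}$. Integrating over $\mathcal D$ shows that $c_{\mathcal D}$ is a positive multiple of $[\overline{\mathcal C}]\cdot[\overline{\mathcal D}]$. This number is $1$ for the cell $\mathcal C'$ dual to $\mathcal C$, and $0$ for the others. Thus the density is nonnegative.

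\textit{Step 3: the density is somewhere positive.}
Let $\Pi$ be a local lift of the period map, with values in $G/P$. By Proposition \ref{propas}.(1), at a general point $\Pi$ meets a translate of $\mathcal C$ in an isolated point. The set of pairs $(\gamma,x)$ with $\Pi(x)\in\gamma\mathcal C$ is a manifold of dimension $\dim G$. Its projection to $G$ has an isolated point in a fiber, so it is a local isomorphism somewhere. At such a point, $\Pi$ meets a translate of $\mathcal C$ transversally.

The cells $\mathcal C$ and $\mathcal C'$ meet transversally in one $T$-fixed point. Moving it to the base point, we write $\mathfrak u=\mathfrak c\oplus\mathfrak c'$, where the two tangent spaces are sums of root spaces. Since $\mathcal C$ is homogeneous, any translate of $\mathcal C$ through the base point has tangent space $\pi\mathfrak c$ for some $\pi\in P$. The group $P$ acts on the subspace $\fg^{-1}$ of the tangent space through $L$.

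Transversality therefore gives $l\in L$ such that $l\mathfrak a$ projects isomorphically onto $\mathfrak c'$ along $\mathfrak c$. This projection preserves $\fg^{-1}$. Hence $\mathfrak c'\subset\fg^{-1}$, so that $\mathcal K_{\mathcal C'}$ occurs in $\mathcal K$. In addition, $\bigwedge^d l\mathfrak a$ is not orthogonal to $\bigwedge^d\mathfrak c'$. Thus $\mathrm{pr}_{\mathcal C'}(\bigwedge^d\mathfrak a)\neq0$, and the density is positive at this point.
\end{proof}

\begin{Rmk}
For an arbitrary variation of Hodge structure, Griffiths transversality forces $\kappa=0$ whenever $\mathfrak c'\not\subset\fg^{-1}$. This obstruction has no analogue on a Shimura variety. Step 3 shows that under big monodromy it never appears in codimension $d$.
\end{Rmk}

\section{An inductive estimate for the intersection numbers}\label{seccount}

\subsection{The setting}
We keep the notation of Section \ref{subsecref}, and assume that
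\[
\dim X=d=d_0\geq1 .
\]
Let $J$ be the largest integer with $d_J>0$, and let $0\leq j\leq J$. Write $\nu:\Theta_j\to\A^{d-d_j}$ for the root coordinates of $\nu_0,\ldots,\nu_{j-1}$. Put
\[
\Sigma_j=\{\nu=0\}\subset\Theta_j,\qquad S_j=z_j^{-1}(\Sigma_j)\subset X_j,\qquad\Psi_j=S_j\cap f_j^{-1}(\Omega_j^\circ).
\]
The variety $\Sigma_j$ is the product of $X$ and an affine space.

We apply Proposition \ref{propas} to $\Sigma_j\times\cF_j$ and to $\Sigma_j\times\Omega_j$, which have codimensions $d-d_j$ and $d$. By Lemma \ref{lemhor}, after shrinking $X$ once and for all, we have an integer $N$ such that:
\begin{enumerate}
\item[(i)] $S_j$ has pure dimension $d_j$;
\item[(ii)] the scheme $S_j\cap f_j^{-1}(\Omega_j)$ is finite, and its local rings have length less than $N$;
\item[(iii)] the same bounds on dimension and length hold for the formal schemes (\ref{eqgerm}) in characteristic $0$.
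\end{enumerate}
The lower bound in (i) holds because $S_j$ is defined by $d-d_j$ equations.

We write $f_j=\beta_j\psi_j$, where $\beta_0=1$, $\psi_0=f_0$, and for $j\geq1$
\[
\beta_j=\bar q_{j-1}\in G_j,\qquad\psi_j=a_{j-1}Q_j=\sigma\bigl(\iota(\bar b_{j-1})Q_j\bigr).
\]
Finally, we put
\[
e_j=\sum_{i<j}(i+1)m_i+(j+1)d_j,\qquad\text{so that}\qquad e_0=d,\quad e_j=e_{j-1}+d_j .
\]

A \textit{denominator at level $j$} is a form $\eta$ of degree $O(p^j)$, divisible by $\ell$, with the following properties. The set $\{\eta\neq0\}$ is contained in $X_j$. The coordinates of $z_j$ and of $\beta_j^{\pm1}$ are quotients of forms by $\eta^C$, where $C=O(1)$. Multiplying a denominator by a nonzero form of degree $O(p^j)$ gives another denominator.

\begin{Lem}\label{lemsize}
Assume that $X_j$ is nonempty.
\begin{enumerate}
\item There is a denominator $\eta_j$ at level $j$ with $\{\eta_j\neq0\}=X_j$.
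\item The maps $f_j$ and $\psi_j$ are given, in a fixed projective embedding of $\cF_j$, by forms of degree $O(p^{j+1})$ with no common zero on $X_j$.
\item The degree of the closure of $S_j$ is $O(p^{e_j-(j+1)d_j})$.
\end{enumerate}
\end{Lem}

\begin{proof}
Take $\eta_0=\ell$. The entries of $u_0$ and $\bar q_0$ in the decomposition (\ref{eqdec}) are ratios of the minors in Lemma \ref{lemg}. The denominators are the principal minors, whose nonvanishing defines $X_1$. This gives $\eta_1$, and also (2) for $j=0$.

Suppose that $j\geq1$ and that $\eta_j$ is given. The coordinates of $a_{j-1}$ are $p$-th powers of fixed polynomials in $z_j$. So the coordinates of $a_{j-1}$ and of $g_j=\beta_ja_{j-1}$ are quotients of forms by a bounded power of $\eta_j^p$. This gives (2). For $\eta_{j+1}$, we take $\eta_j^p$ times the numerator of the function of $g_j$ whose nonvanishing defines $G_j^\circ$.

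The $m_i$ coordinates of $\nu_i$ have numerators of degree $O(p^{i+1})$. Thus (3) follows from B\'ezout's theorem.
\end{proof}

\subsection{The contribution of the boundary}
In this subsection and the next, we fix $j$ and put $m=d_j$. We omit the index $j$ from $z,f,\beta,\psi,\Theta,\Sigma,\cF$ and $\Omega$.

Let $K\supset k$ be a complete algebraically closed field with a nontrivial non-archimedean absolute value. Since $\bX_k$ is proper, a form has a well-defined absolute value, at most $1$, at each point of $\bX(K)$. Likewise $\cF(K)$ has a natural distance, bounded by $1$.

The next lemma says that $f$ cannot approach $\Omega$ quickly near the boundary.

\begin{Lem}\label{lemloj}
Let $\eta$ be a denominator. There is $C=O(1)$ with the following property. If $x\in S_j(K)$ and $\delta=|\eta(x)|$ satisfies $0<\delta<1$, then
\[
\mathrm{dist}\bigl(f(x),\Omega(K)\bigr)>\delta^C .
\]
\end{Lem}

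\begin{proof}
The letter $C$ denotes positive integers which are $O(1)$ and may increase from line to line. We will deform an approximate solution to an exact one.

\textit{Step 1: analytic bounds.}
Take local coordinates of $\bX$, from a fixed finite atlas, on the residue polydisc of $x$. On the open polydisc of radius $\delta$ around $x$, we have $|\eta|=\delta$. So $z$ and $\beta^{\pm1}$ are analytic and bounded by $\delta^{-C}$ there. The inverse of the Jacobian matrix of $X\to\A^d$ is also bounded by $\delta^{-C}$. By the inverse function theorem, $t\mapsto x+t$ is an analytic map from $|t|\leq\delta^C$ into this polydisc.

We claim that $f(x+t)$ stays in the residue polydisc of $f(x)$ for $|t|\leq\delta^C$. If $j\geq1$, then
\[
f(x+t)=\beta(x+t)\,\phi\bigl(\bar b_{j-1}(x+t)\bar b_{j-1}(x)^{-1}\bigr)\,\beta(x)^{-1}f(x).
\]
By Cauchy's estimates, the matrix in front of $f(x)$ is congruent to $1$ once $C$ is large. If $j=0$, we use that the conjugate filtration is a section of the flag bundle over all of $\bX_k$. In a local frame of $\bH$, it therefore moves by at most $\delta^{-C}|t|$. The change of frame and its inverse are bounded by $\delta^{-C}$. This proves the claim.

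Choose an affine chart $\A^e$ of $\cF$, from a fixed finite cover, which contains the reduction of $f(x)$. In this chart, $f(x+t)$ is analytic and bounded by $1$. Let $\varepsilon_1,\varepsilon_2,\ldots$ be fixed equations of $\Omega\cap\A^e$.

\textit{Step 2: a fixed identity.}
Let $\mathcal R$ be the coordinate ring of $\Sigma\times(\Omega\cap\A^e)$ in characteristic $0$, with universal point $(z,y)$. Let $I\subset\mathcal R[t]/\fm^N$ be generated by the coordinates of $\nu(z(t))$ and by the $\varepsilon_l(\tau_j(z;t)y)$. By (iii), the quotient by $I$ is locally generated by $N-1$ elements as an $\mathcal R$-module. The Cayley--Hamilton theorem and a partition of unity give monic polynomials $\Lambda_i\in\mathcal R[t_i]$ of degree $N-1$ with
\begin{equation}\label{eqch}
\Lambda_i(t_i)\in I\qquad(1\leq i\leq d).
\end{equation}
We fix expressions for the $\Lambda_i$ in terms of the generators of $I$. They remain valid for large $p$.

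\textit{Step 3: solving the equations.}
Let $\rho$ be a power of $\delta$, to be chosen. Suppose that $y\in\Omega(K)$ satisfies $|y-f(x)|\leq\rho^N$. On the polydisc
\[
\mathbb D=\{(t,v)\in\A^d\times\A^e\mid|t|\leq\rho,\ |v|\leq\rho^N\},
\]
consider the analytic subspace $\mathcal V$ defined by
\[
\nu(z(x+t))=0,\qquad\varepsilon_l(f(x+t)+v)=0\quad\text{for all $l$}.
\]

Evaluate the expressions for (\ref{eqch}) at $(z(x),y)$. Their coefficients are bounded by $\delta^{-C}$. In them, replace the generators of $I$ by the equations of $\mathcal V$. By Lemma \ref{lemhor}, the expansions of $z(x+t)$ and $f(x+t)$ agree with (\ref{eqflow}) modulo $\fm^N$. By Step 1, the terms of order at least $N$ are bounded by $\delta^{-C}\rho^N$ on $\mathbb D$. The same bound holds for the errors caused by $v$ and by $y-f(x)$. Thus the ideal of $\mathcal V$ contains functions
\[
\Lambda_i(t_i)+\Lambda_i'(t,v)\qquad\text{with}\quad\sup_{\mathbb D}|\Lambda_i'|\leq\delta^{-C}\rho^N ,
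\]
where $C$ does not depend on $\rho$.

We take $\rho=\delta^{C+1}$. Since $\Lambda_i$ is monic,
\[
\sup_{\mathbb D}|\Lambda_i|\geq\rho^{N-1}>\sup_{\mathbb D}|\Lambda'_i| .
\]
After rescaling, the $i$-th function therefore reduces to a nonzero polynomial in $t_i$ alone. This polynomial is not constant, because $\mathcal V$ contains $(0,y-f(x))$. A map of affinoid spaces with finite reduction is finite (Section 6.3.5 of \cite{BGR}). We apply this to the map on $\mathbb D$ given by these $d$ functions and $v$. It follows that $\mathcal V$ is finite over the polydisc $|v|\leq\rho^N$.

Near $(0,y-f(x))$, the substitution $v\mapsto f(x+t)+v$ identifies $\mathcal V$ with a subspace of $\A^d\times\Omega$ defined by $d-m$ equations. Hence
\[
\dim\mathcal V\geq d+(e-m)-(d-m)=e .
\]
So $\mathcal V$ maps onto the polydisc, and has a point with $v=0$. In other words, some $x+t$ lies in $S_j\cap f^{-1}(\Omega)$. This is a finite $k$-scheme by (ii), so $x+t$ is a $k$-point. Then $|\eta(x+t)|$ is $0$ or $1$, whereas it equals $\delta$. This contradiction proves the lemma.
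\end{proof}

\begin{Prop}\label{propcount}
Let $Z\subset X$ be a fixed hypersurface section, and let $S$ be $S_j\setminus Z$ with its reduced structure. Then
\[
N\cdot\#\bigl(S\cap f^{-1}(\Omega)\bigr)\geq\deg_\Omega(\psi|_S)-O(p^{e_j-1}).
\]
\end{Prop}

\begin{proof}
We will deform $\beta$ to a general constant, and bound the number of solutions which escape to the boundary.

Regard a big Bruhat cell of $G_j$ as an open subset of an affine space. Choose $\gamma_0\in G_j(k)$ such that $\gamma_0\beta$ lies in the big cell at each generic point of $S$. Let $\eta$ be the product of $\eta_j$, an equation of $Z$, and the numerator of the function of $\gamma_0\beta$ whose nonvanishing defines the big cell. This is a denominator, and $S^\circ=S\cap\{\eta\neq0\}$ is dense in $S$.

Next choose a general $\gamma\in G_j(k)$. Using the affine coordinates of the big cell, put
\[
\beta^{(s)}=\gamma_0^{-1}\bigl((1-s)\gamma_0\beta+s\gamma_0\gamma\bigr).
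\]
The map $(x,s)\mapsto\beta^{(s)}(x)\psi(x)$ is defined on an open subset of $S^\circ\times\A^1$ which contains the fibers over $0$ and $1$. It equals $f$ at $s=0$ and $\gamma\psi$ at $s=1$. It is given by forms of bidegree $(O(p^{j+1}),O(1))$.

The inverse image of $\Omega$ has dimension at least $1$ everywhere. Its fiber over $s=1$ is finite, of total multiplicity $\deg_\Omega(\psi|_S)$. Thus the components which meet this fiber are curves on which $s$ is not constant. Let $\Gamma$ be their sum, taken with intersection multiplicities. We pass to the smooth projective models of these curves. Then
\begin{equation}\label{eqdegs}
\deg(s|_\Gamma)\geq\deg_\Omega(\psi|_S).
\end{equation}

To bound the degree of $\cO(1)$ on $\Gamma$, we cut $S$ by a general hyperplane. The points of $\Gamma$ over this hyperplane are isolated solutions on the product of $\A^1$ and a variety of dimension $m-1$. By the second fact in Section \ref{secdeg}, B\'ezout's theorem and Lemma \ref{lemsize}.(3),
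\begin{equation}\label{eqdeggamma}
\deg(\cO(1)|_\Gamma)=O\bigl(\deg S\cdot p^{(j+1)(m-1)}\bigr)=O(p^{e_j-j-1}).
\end{equation}

We now count the zeros of $s$ on $\Gamma$. A zero at which $\eta\neq0$ lies over a point $x$ of $S\cap f^{-1}(\Omega)$. The total multiplicity of the zeros over $x$ is at most the intersection multiplicity of $f$ with $\Omega$ at $x$. This is less than $N$, by (ii) and Proposition 7.1 of \cite{Ful}.

A zero at which $\eta=0$ defines a valued field $K$ and a point $x\in S(K)$ with $0<\delta=|\eta(x)|<1$. We claim that $|s|\geq\delta^{C'}$ for some $C'=O(1)$. We may assume that $|s|\leq\delta^C$ with $C$ large. Then the entries of $\beta^{(s)}\beta^{-1}-1$ are bounded by $\delta^{-C}|s|$. This bound is uniform in $\gamma_0$ and $\gamma$, since they are defined over $k$. As $\beta^{(s)}\beta^{-1}f(x)$ lies in $\Omega$, the claim follows from Lemma \ref{lemloj}.

Therefore $\mathrm{ord}(s)\leq C'\,\mathrm{ord}(\eta)$ at every such zero. By (\ref{eqdeggamma}), these zeros contribute at most
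\[
C'\cdot\deg\eta\cdot\deg(\cO(1)|_\Gamma)=O(p^{e_j-1})
\]
to $\deg(s|_\Gamma)$. Together with (\ref{eqdegs}), this completes the proof.
\end{proof}

\subsection{The contribution of the smaller Schubert cells}
Put $\partial\Omega=\Omega\setminus\Omega^\circ$.

\begin{Prop}\label{propdegenerate}
For every $\epsilon>0$, there is a fixed hypersurface section $Z_\epsilon\subset X$ such that, for large $p$,
\[
\#\bigl((S_j\setminus Z_\epsilon)\cap f^{-1}(\partial\Omega)\bigr)\leq\epsilon p^{e_j}.
\]
\end{Prop}

\begin{proof}
We first construct an auxiliary function in characteristic $0$. Let $e=\dim\cF$. Let $M_0$ and $b$ be positive integers, and put $M=M_0b$. By (iii), the module
\[
\mathcal M=\cO(\Sigma)[t]/\bigl(\nu(z(t)),\fm^M\bigr)
\]
has generic rank $O(M^m)$. Choose $0\neq\theta\in\cO(\Sigma)$ such that $\mathcal M[1/\theta]$ is free. We extend functions from $\Sigma$ to $\Theta$ by the coordinate projection. Consider the linear map
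\[
\cO(\Sigma)\otimes H^0(\cF,\cO(b))\longrightarrow\mathcal M[1/\theta]\otimes H^0(\partial\Omega,\cO(b)),\qquad
A\longmapsto A\bigl(z(t),\tau_j(z;t)y\bigr)\big|_{y\in\partial\Omega}.
\]

The source has rank of order $b^e$ over $\cO(\Sigma)$. The target has rank $O(M^mb^{e-m-1})$. For given $M_0$, we choose $b$ so large that the first rank exceeds the second.

In terms of bases, the map is a matrix of differential operators. After clearing denominators, it raises the degree of a polynomial by a bounded amount. The dimension of the space of functions of degree at most $D$ on $\Sigma$ is eventually a polynomial in $D$. Comparing dimensions as $D\to\infty$, we find a nonzero $A$ in the kernel.

We replace $A$ by $\theta^MA$. Then at every geometric point $(z,y)$ of $\Sigma\times\partial\Omega$, including those with $\theta(z)=0$, we have
\begin{equation}\label{eqaux}
A\bigl(z(t),\tau_j(z;t)y\bigr)\in\bigl(\nu(z(t)),\fm^M\bigr).
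\end{equation}
This remains true for large $p$.

Since $\Sigma\times\cF$ is irreducible, the zero locus of $A$ in it has codimension $d-m+1$ in $\Theta\times\cF$. Let $Z_\epsilon$ contain the hypersurface given by Proposition \ref{propas} for this locus. Then the zero locus of $A(z,f)$ on $S_j\setminus Z_\epsilon$ has dimension at most $m-1$.

We cut $S_j\setminus Z_\epsilon$ by the pull-backs of $m-1$ general hypersurfaces of a fixed degree containing $\Omega$. The base locus is finite by (ii). So we obtain a curve $\Gamma$ through all the points to be counted, and $A(z,f)$ vanishes on no component of $\Gamma$. By Lemma \ref{lemsize}, we have
\[
\deg\Gamma\leq C_0\,p^{e_j-j-1},
\]
where $C_0$ is independent of $M_0$ and $b$. By the same lemma, the numerator of $A(z,f)$ is a form of degree at most $C_0bp^{j+1}+O(p^j)$.

By (\ref{eqaux}) and Lemma \ref{lemhor}, this form vanishes on $\Gamma$ to order at least $M$ at each point to be counted. For large $p$, the number of these points is therefore at most $2C_0^2\,p^{e_j}/M_0$. It remains to take $M_0\geq2C_0^2/\epsilon$.
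\end{proof}

\subsection{The induction}\label{subsecind}

\begin{Thm}\label{thmcount}
For $0\leq j\leq J$, there is $\kappa_j>0$ with the following property. For every fixed hypersurface section $Z\subset X$ and all large $p$,
\[
\#(\Psi_j\setminus Z)\geq\kappa_jp^{e_j}.
\]
At each point of $\Psi_J$, the $F$-zip is given by $y\omega$ for some $y\in G_{J+1}(k)$. It is a specialization of the $F$-zip given by $\omega$.
\end{Thm}

Here the lower bound on $p$ depends on $Z$, but $\kappa_j$ does not.

\begin{proof}
We use induction on $j$. Put $\kappa_{-1}=\kappa/2$, where $\kappa$ is given by Proposition \ref{propdeg} for $\Omega_0$. We claim that, for every $Z$ and large $p$,
\begin{equation}\label{eqmainterm}
\deg_{\Omega_j}\bigl(\psi_j|_{S_j\setminus Z}\bigr)\geq\kappa_{j-1}p^{e_j}.
\end{equation}
For $j=0$, this is Proposition \ref{propdeg}.

For $j\geq1$, we have $\psi_j=\sigma\circ\lambda$ with $\lambda=\iota(\bar b_{j-1})Q_j$. By Lemma \ref{lemzip}.(4),
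\[
S_j\cap\lambda^{-1}(\Omega_j^\circ)=\Psi_{j-1}.
\]
This set is finite, so its points are isolated in $S_j\cap\lambda^{-1}(\Omega_j)$. Hence $\deg_{\Omega_j}(\lambda|_{S_j\setminus Z})\geq\kappa_{j-1}p^{e_{j-1}}$. Since $\sigma^*[\Omega_j]=p^{d_j}[\Omega_j]$ and $e_j=e_{j-1}+d_j$, we obtain (\ref{eqmainterm}).

Put $\kappa_j=\kappa_{j-1}/(3N)$. We enlarge $Z$ so that it contains $Z_\epsilon$ with $\epsilon=\kappa_j$. By Proposition \ref{propcount} and (\ref{eqmainterm}), at least $2\kappa_jp^{e_j}$ points of $S_j\setminus Z$ map to $\Omega_j$. By Proposition \ref{propdegenerate}, at most $\kappa_jp^{e_j}$ of them map to $\partial\Omega_j$. This proves the inequality.

At a point of $\Psi_J$, we have $\nu_0=\cdots=\nu_J=1$. By Lemma \ref{lemzip}.(1)--(2), $g_0$ is $E_0$-equivalent to $y=g_{J+1}\in G_{J+1}$. Since $d_{J+1}=0$, the orbit $E_{J+1}\cdot1$ is dense in $G_{J+1}$. It is contained in $E_0\cdot1$, so $y$ lies in the closure of $E_0\cdot 1$.
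\end{proof}

\subsection{The proof of Theorem \ref{main}}\label{secproof}
We return to an arbitrary pair $(X,H)$ with big monodromy. We may assume that $U$ is affine.

For $1\leq c\leq d$, a general linear section of $U$ of dimension $c$ has the same monodromy, by the Lefschetz theorem for fundamental groups. Its period map is generically an immersion. We can choose it over a number field. So in (1) we may also assume that $\dim X=d$. By Lemma \ref{lemprep} and Proposition \ref{propdim}, we may shrink $U$ so that the locus of every $F$-zip of codimension $c$ has dimension at most $\max(0,d-c)$.

Since $\mathcal W$ is finite, it suffices to treat the orbit of a single $\omega$, of codimension $c\leq d$. Let $W\subset U_k$ be the locus of its specializations. If $c=0$, then $W=U_k$. If $c\geq1$, we take a general linear section of dimension $c$, prepare it by Lemma \ref{lemprep}, and apply Theorem \ref{thmcount}. This shows that $W$ is nonempty for large $p$, which settles the case $c=d$.

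Suppose that $c<d$. \'Etale locally, $W$ is the inverse image of a closed subset of pure codimension $c$ in a smooth variety. So each component of $W$ has dimension at least $d-c$. The locus of the proper specializations has dimension at most $d-c-1$. Therefore the locus of $\omega$ is dense in $W$, and has pure dimension $d-c$. This completes the proof. \qed

\section{Application 1: The Hasse--Witt matrix of a hypersurface}\label{secapp1}

Let $H$ be the primitive cohomology of the family of smooth hypersurfaces of dimension $n\geq2$ and degree $D\geq n+2$. It has big monodromy by \cite{Be}. By the local Torelli theorem \cite{Gri}, the image of its period map has dimension
\[
d=\binom{D+n+1}{n+1}-(n+2)^2 .
\]
We have $h^0=h=\binom{D-1}{n+1}$. If $n$ is even, then $V^{n/2}\neq0$. We can then change the sign of an element of $\widehat G$ by a reflection of $V^{n/2}$ which normalizes $T$.

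\begin{proof}[The proof of Theorem \ref{thmhw}]
Let $G'$ be the component of $\widehat G_k$ with the sign of $H$. For $g\in G'$, let $A(g)\in\mathrm{End}(V^0)$ be the block of $g$ from $V^0$ to $V^0$. If $g$ represents the $F$-zip of $Y$, then $A(g)$ is the matrix of Frobenius on $H^n(Y,\cO_Y)=H/\Fil^1$.

We claim that the morphism $A:G'\to\mathrm{End}(V^0)$ is surjective. By exchanging $a$ basis vectors of $V^0$, up to sign, with the dual vectors in $V^n$, we obtain a block of corank $a$, for any $0\leq a\leq h$. The group $L$ maps onto $\mathrm{GL}(V^0)$. Multiplying by $L$ on both sides, we obtain all matrices of corank $a$.

The matrices of a given Frobenius module form one orbit under twisted conjugation by $\mathrm{GL}(V^0)$. Its codimension is the dimension of the automorphism group of the module. The bijective part has a finite automorphism group. The homomorphisms between nilpotent blocks of sizes $a$ and $b$ form a variety of dimension $\min(a,b)$. Thus the codimension is
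\[
c=\sum_{i,j}\min(\lambda_i,\lambda_j).
\]

The inverse image of this orbit under $A$ is nonempty and has codimension at most $c$. It is a finite union of orbits of $F$-zips. Hence some admissible $F$-zip of codimension at most $c$ has the given Frobenius module. If $c<d$, this $F$-zip occurs by Theorem \ref{main}.

For the last assertion, we take a single nilpotent block of size $a\leq h$. Then $c=a$ and the $p$-rank is $h-a$, so it suffices to show that $h<d$. The number $\binom{D+n+1}{n+1}-h$ counts the monomials of degree $D$ in $n+2$ variables which omit some variable. Counting only those which involve at most two variables, we see that it is at least
\[
(n+2)+\binom{n+2}{2}(n+1)>(n+2)^2 . \qedhere
\]
\end{proof}

\section{Application 2: The height of Calabi--Yau hypersurfaces}\label{secapp2}

We keep the notation of Section \ref{secapp1}, with $n\geq3$ and $D=n+2$. Then $h^0=1$ and $h^1=h^{1,n-1}=d$. Let $v_0$ span $V^0$, and let $v_1,\ldots,v_d$ be a basis of $V^1$ consisting of eigenvectors for $T$. Since $n\geq3$, the subspace $V^0\oplus V^1$ is totally isotropic.

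The Artin--Mazur formal group of $Y$ has dimension one. Its Dieudonn\'e module gives the part of $H^n_{\mathrm{cris}}(Y)$ of slope less than $1$ (cf.\ \cite{AM}). So $Y$ has finite height $a$ as soon as the slope $1-1/a$ occurs. The following lemma reads this off from the $F$-zip. It is in the spirit of \cite{Og} and \cite{vdGK}.

\begin{Lem}\label{lemht}
Let $1\leq a\leq d+1$. Suppose that the $F$-zip of $Y$ is given by an element $g$ which permutes lines cyclically as follows:
\[
kv_0\to kv_1\to\cdots\to kv_{a-1}\to kv_0 .
\]
Then $Y$ has height $a$.
\end{Lem}

\begin{proof}
Let $M$ be the primitive crystalline cohomology, a free module over $W=W(k)$. Let $\Phi$ be its Frobenius. Put $M^1=\Phi^{-1}(pM)\cap M$ and $\Phi'=\Phi/p$. By Mazur's theorem (Theorem 8.26 of \cite{BO}), $M^1$ is the inverse image of $\Fil^1$, and the maps $\varphi_0$ and $\varphi_1$ are induced by $\Phi$ and $\Phi'$.

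Let $w\in M$ lift $v_0$, so that $M=Ww+M^1$. Put $w_i=p\Phi'^{\,i}w$ for $1\leq i\leq a$. By induction, for $i<a$, the reduction of $w_i$ is a linear combination of $v_1,\ldots,v_i$ in which $v_i$ has a nonzero coefficient. Hence $w_1,\ldots,w_{a-1}$ lie in $M^1$, and $w_a$ lies in $M\setminus M^1$.

We have $\Phi'(pM)\subset pM+Ww_1$. By induction,
\[
p\Phi'^{\,i}M\subset pM+Ww_1+\cdots+Ww_i\qquad(0\leq i\leq a).
\]
Thus $p\Phi'^{\,a}$ preserves $M$. It also preserves $M^1$, because $p\Phi'^{\,a}M^1\subset p\Phi'^{\,a-1}M\subset M^1$. It is bijective on $M/M^1$, since it sends $w$ to $w_a$. So $p^{1-a}\Phi^a$ has a slope $0$, and $\Phi$ has a slope $1-1/a$.
\end{proof}

\begin{proof}[The proof of Theorem \ref{thmht}]
By \cite{vdGK}, no finite height exceeds $d+1$. Let $1\leq a\leq d+1$.

Let $\omega$ permute $v_0\to v_1\to\cdots\to v_{a-1}\to v_0$, and permute the dual vectors in the same way. Let it fix the other basis vectors, except for a reflection of $V^{n/2}$ if this is needed to obtain the sign of $H$. We may assume that $\omega\in\mathcal W$.

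By Lemma \ref{lemzip}.(3), the codimension of $\omega$ is $\sum_j m_j$. This is the number of roots $\alpha$ such that $\mu_0(\alpha)<0$ and the first nonzero term of $\mu_1(\alpha),\mu_2(\alpha),\ldots$ is positive. Let $\chi_i$ be the character of $T$ on $v_i$. Since $n\geq3$, the sequence $\mu_\bullet(\alpha)$ can change sign only if $\alpha=\chi_i-\chi_l$ with $i,l<a$. Among these, the roots with $\mu_0<0$ are the $\chi_0-\chi_l$ with $1\leq l<a$. They satisfy
\[
\mu_0=-1,\qquad\mu_1=\cdots=\mu_{l-1}=0,\qquad\mu_l=1 .
\]
Thus $m_0=\cdots=m_{a-2}=1$, the other $m_j$ vanish, and the codimension is $a-1$.

If $a\leq d$, then the $F$-zip given by $\omega$ occurs by Theorem \ref{main}. The corresponding hypersurface has height $a$ by Lemma \ref{lemht}.

If $a=d+1$, then the codimension is $d$ and $J=d-1$. As in Section \ref{secproof}, we apply Theorem \ref{thmcount} to a general linear section of dimension $d$. We obtain a smooth hypersurface whose $F$-zip is given by $y\omega$ with $y\in G_d(k)$.

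The group $G_d$ preserves the gradings $\omega^iV^\bullet$ for $1\leq i\leq d$. So for each such $i$, it preserves the line $kv_i$ and the span of the vectors $v_l$ with $0\leq l\leq d$ and $l\neq i$. Hence it preserves each of the lines $kv_0,\ldots,kv_d$. Therefore $y\omega$ permutes these lines cyclically, and the height is $d+1$ by Lemma \ref{lemht}.
\end{proof}

\begin{thebibliography}{99}

\bibitem[ALT]{ALT} K. Adiprasito, G. Liu, and M. Temkin, \textit{Semistable reduction in characteristic 0}, arXiv:1810.03131.

\bibitem[And92]{An} Y. Andr\'e, \textit{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. 82 (1992) 1--24.

\bibitem[AM77]{AM} M. Artin and B. Mazur, \textit{Formal groups arising from algebraic varieties}, Ann. Sci. \'Ecole Norm. Sup. (4) 10 (1977) 87--131.

\bibitem[BT]{BT} B. Bakker and J. Tsimerman, \textit{Functional transcendence of periods and the geometric Andr\'e--Grothendieck period conjecture}, arXiv:2208.05182.

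\bibitem[Bea86]{Be} A. Beauville, \textit{Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes}, Lecture Notes in Math. 1194, Springer (1986) 8--18.

\bibitem[BO78]{BO} P. Berthelot and A. Ogus, \textit{Notes on Crystalline Cohomology}, Princeton Univ. Press (1978).

\bibitem[BCFN]{BCFN} D. Bl\'azquez-Sanz, G. Casale, J. Freitag, and J. Nagloo, \textit{A differential approach to Ax--Schanuel, I}, arXiv:2102.03384.

\bibitem[BGR84]{BGR} S. Bosch, U. G\"untzer, and R. Remmert, \textit{Non-Archimedean Analysis}, Grundlehren Math. Wiss. 261, Springer (1984).

\bibitem[CKS86]{CKS} E. Cattani, A. Kaplan, and W. Schmid, \textit{Degeneration of Hodge structures}, Ann. of Math. 123 (1986) 457--535.

\bibitem[CY20]{CY} S. Cho and T. Yamauchi, \textit{A reformulation of the Siegel series and intersection numbers}, Math. Ann. 377 (2020) 1757--1826.

\bibitem[Ful98]{Ful} W. Fulton, \textit{Intersection Theory}, second edition, Springer (1998).

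\bibitem[vdGK03]{vdGK} G. van der Geer and T. Katsurada, \textit{On the height of Calabi--Yau varieties in positive characteristic}, Doc. Math. 8 (2003) 97--113.

\bibitem[Gri69]{Gri} P. Griffiths, \textit{On the periods of certain rational integrals I, II}, Ann. of Math. 90 (1969) 460--541.

\bibitem[GS69]{GS} P. Griffiths and W. Schmid, \textit{Locally homogeneous complex manifolds}, Acta Math. 123 (1969) 253--302.

\bibitem[GK93]{GK} B. Gross and K. Keating, \textit{On the intersection of modular correspondences}, Invent. Math. 112 (1993) 225--245.

\bibitem[Hru]{Hr} E. Hrushovski, \textit{The elementary theory of the Frobenius automorphisms}, arXiv:math/0406514.

\bibitem[Ill90-1]{Ill1} L. Illusie, \textit{Ordinarit\'e des intersections compl\`etes g\'en\'erales}, The Grothendieck Festschrift II, Birkh\"auser (1990).

\bibitem[Ill90-2]{Ill2} L. Illusie, \textit{R\'eduction semi-stable et d\'ecomposition de complexes de de Rham \`a coefficients}, Duke Math. J. 60 (1990) 139--185.

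\bibitem[IKN05]{IKN} L. Illusie, K. Kato, and C. Nakayama, \textit{Quasi-unipotent logarithmic Riemann--Hilbert correspondences}, J. Math. Sci. Univ. Tokyo 12 (2005) 1--66.

\bibitem[Katz70]{Katz} N. Katz, \textit{Nilpotent connections and the monodromy theorem: applications of a result of Turrittin}, Publ. Math. IH\'ES 39 (1970) 175--232.

\bibitem[KTY]{KTY} T. Kawakami, T. Takamatsu, and S. Yoshikawa, \textit{Fedder type criteria for quasi-$F$-splitting}, arXiv:2204.10076.

\bibitem[Kle74]{Kl} S. Kleiman, \textit{The transversality of a general translate}, Compositio Math. 28 (1974) 287--297.

\bibitem[Kob75]{Kob} N. Koblitz, \textit{$p$-adic variation of the zeta-function over families of varieties defined over finite fields}, Compositio Math. 31 (1975) 119--218.

\bibitem[Kol87]{Kol} J. Koll\'ar, \textit{Subadditivity of the Kodaira dimension: fibers of general type}, Algebraic Geometry, Sendai 1985, Adv. Stud. Pure Math. 10 (1987) 361--398.

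\bibitem[Kos61]{Kos} B. Kostant, \textit{Lie algebra cohomology and the generalized Borel--Weil theorem}, Ann. of Math. 74 (1961) 329--387.

\bibitem[LZ22]{LZ} C. Li and W. Zhang, \textit{On the arithmetic Siegel--Weil formula for GSpin Shimura varieties}, Invent. Math. 228 (2022) 1353--1460.

\bibitem[MW04]{MW} B. Moonen and T. Wedhorn, \textit{Discrete invariants of varieties in positive characteristic}, Int. Math. Res. Not. (2004), no. 72, 3855--3903.

\bibitem[Ogu01]{Og} A. Ogus, \textit{On the Hasse locus of a Calabi--Yau family}, Math. Res. Lett. 8 (2001) 35--41.

\bibitem[PWZ11]{PWZ} R. Pink, T. Wedhorn, and P. Ziegler, \textit{Algebraic zip data}, Doc. Math. 16 (2011) 253--300.

\bibitem[Rob14]{Rob} C. Robles, \textit{Schubert varieties as variations of Hodge structure}, Selecta Math. 20 (2014) 719--768.

\bibitem[Ste69]{St} S. A. Stepanov, \textit{The number of points of a hyperelliptic curve over a finite prime field}, Izv. Akad. Nauk SSSR Ser. Mat. 33 (1969) 1171--1181.

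\bibitem[SV86]{SV} K.-O. St\"ohr and J. F. Voloch, \textit{Weierstrass points and curves over finite fields}, Proc. London Math. Soc. 52 (1986) 1--19.

\bibitem[Urb]{Ur} D. Urbanik, \textit{Algebraic cycle loci at the integral level}, arXiv:2206.11389.

\bibitem[UY]{UY} D. Urbanik and Z. Yang, \textit{Special loci in the moduli of curves}, arXiv:2610.08382.

\end{thebibliography}
\end{document}
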